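# The phase transition of the quenched random Ising ferromagnet is sharp

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider the Ising model on $\mathbb Z^d$, or on any transitive graph, with independent nonnegative random couplings and independent site dilution. We prove that at every temperature above the onset of spontaneous magnetization, the disorder-averaged susceptibility is finite and correlations decay exponentially. This covers the whole Griffiths phase, for every coupling law. It follows that the self-dual random-bond Ising model on $\mathbb Z^2$ orders exactly at its self-dual point, at every disorder strength. The proof uses a convexity inequality of Pei to convert changes of the disorder into temperature derivatives, and combines it with a one-sided logarithmic Sobolev inequality.

## 1. Introduction

Let $\mathbb G$ be an infinite, connected, vertex-transitive graph of finite degree $\Delta$. Fix a vertex $o$, and let $B_n$ be the ball of radius $n$ around it. Let $(J_e)$ be iid with values in $[0,\infty)$. Let $(\xi_x)$ be iid Bernoulli$(\rho)$ variables, independent of $J$, with $0<\rho\le1$. On a finite vertex set $\Lambda$, the Ising measure $\langle\cdot\rangle_{\Lambda,\beta,h}$ has weights
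$$\exp\Big(\sum_{xy\subset\Lambda}\beta J_{xy}\xi_x\xi_y\,\sigma_x\sigma_y+h\sum_{x\in\Lambda}\sigma_x\Big),\qquad \sigma\in\{\pm1\}^\Lambda .$$
A superscript $+$ denotes plus boundary conditions, and $\mathbb E$ is the average over $(J,\xi)$. Put
$$\theta_n(\beta)=\mathbb E\langle\sigma_o\rangle^+_{B_n,\beta,0},\qquad m^*(\beta)=\lim_{n}\theta_n(\beta),\qquad \beta_c=\inf\{\beta:m^*(\beta)>0\},$$
$$G_\beta(x,y)=\sup_\Lambda\mathbb E\langle\sigma_x\sigma_y\rangle_{\Lambda,\beta,0},\qquad \chi(\beta)=\sum_yG_\beta(o,y).$$

**Theorem 1.**

(a) For every $\beta<\beta_c$ we have $\chi(\beta)<\infty$, and there are $c,C>0$ such that $\theta_n(\beta)\le Ce^{-cn}$ for all $n$.

(b) For every $\beta>\beta_c$ we have $\chi(\beta)=\infty$.

(c) If $J_e\le1$ and $\beta_c<\infty$, there is $C<\infty$ such that
$$\chi(\beta)\ge\frac1{\Delta(\beta_c-\beta)}\quad(\beta<\beta_c),\qquad m^*(\beta)\ge e^{-C(\beta-\beta_c)^{-17}}\quad(\beta_c<\beta\le\beta_c+1).$$

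The main statement is (a). Since $G_\beta(o,y)\le\theta_n(\beta)$ for $y\notin B_n$, it gives exponential decay of the averaged two-point function. Almost sure exponential decay follows by Borel–Cantelli.

**Corollary 2.** On $\mathbb Z^2$, let $\rho=1$ and let $J_e$ take the values $J_1,J_2>0$ with probability $1/2$ each. Then $\beta_c$ is the unique positive solution of
$$\sinh(2\beta J_1)\sinh(2\beta J_2)=1 .$$

### Previous results

For deterministic invariant couplings, sharpness was proved by Aizenman, Barsky and Fernández [ABF]. Other proofs and extensions are in [DT, DRT] and, for real-valued spins, in [PV, EHL].

With quenched disorder, exponential decay was known under sufficient conditions that do not in general reach $\beta_c$. These come from comparison with Bernoulli percolation [ACCN] and from high-temperature expansions [DKP]. Alexander, Cesi, Chayes, Maes and Martinelli [ACCMM] proved it in a nontrivial portion of the Griffiths phase.

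The formula in Corollary 2 was predicted from duality by Fisch [F], assuming a unique transition. Chayes and Shtengel [CS] proved that the self-dual point has zero magnetization and infinite susceptibility. They noted that their methods do not exclude that it lies inside a whole critical phase. Corollary 2 excludes this for the Ising model. The recent preprint [O] treats the critical planar model with sufficiently weak disorder, and I claim no novelty for Corollary 2 in that regime.

To my knowledge, Theorem 1(a) was open in every dimension $d\ge2$, including for Bernoulli bond dilution and Bernoulli site dilution. This paper does not treat Potts or XY models, and it does not decide whether $m^*(\beta_c)=0$. The exponent $17$ is an artifact of the proof.

### Method and credit

A fixed environment is not invariant, and the averaged measure has no spatial Markov property [W]. In the usual differential inequalities, the contribution of each edge is multiplied by a local magnetization. Here that magnetization is small only on average, and it could be large exactly at the edges that matter. We show that this would force a large temperature derivative.

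The link between disorder and temperature is the key inequality $f''+2\kappa f'\ge0$ of Pei [P], who used it to compare disordered XY models. It bounds the effect of removing an edge or a whole star by a derivative (Lemma 3). We insert this bound into a logarithmic Sobolev inequality that is unaffected by decreasing weights (Lemma 5). We also show that few couplings can have a large effect (Lemma 7).

The result is a differential inequality with coefficient $L^{-18/17}$, where $e^{-L}$ bounds the mean magnetization (Proposition 9). The exponent is larger than one, and this suffices.

The ghost-field strategy is that of [AB, ABF]. The exploration in Section 6 is in the spirit of [DRT, H, V]. Lemma 5 is a one-sided relative of the entropy inequalities in [BLM]. Lemma 7 uses the duplicate variables of Percus and Lebowitz, and a moment argument like that of [IK].

## 2. Finite Ising models

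Let $H=(V,E)$ be a finite multigraph, with loops allowed and couplings $K_f\ge0$. For an edge $f=uv$, write $\sigma_f=\sigma_u\sigma_v$ and $\partial_f=\partial/\partial K_f$. Put
$$Z=Z_H=2^{-|V|}\sum_\sigma e^{\sum_fK_f\sigma_f}.$$
A subscript $U\subset V$ refers to the induced subgraph, and $\langle\cdot\,;\cdot\rangle$ is a covariance. We use the Griffiths inequalities $\langle\sigma_A\rangle\ge0$ and $\langle\sigma_A;\sigma_B\rangle\ge0$ throughout.

In the Edwards–Sokal coupling, given $\sigma$, each edge with $\sigma_f=1$ is independently open ($\omega_f=1$) with probability $1-e^{-2K_f}$. All other edges are closed. The law $\phi$ of $\omega$ is the FK measure. We use the following standard facts [G]:

- $\phi$ is positively associated, and $\phi(x\leftrightarrow z)=\langle\sigma_x\sigma_z\rangle$.
- Conditioning an edge to be closed deletes it. Conditioning it to be open contracts it.
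- For every event $A$ and every $f$ with $K_f>0$,

$$\partial_f\phi(A)=\frac{2\operatorname{Cov}_\phi(1_A,\omega_f)}{1-e^{-2K_f}}.\tag{1}$$

The next lemma is the Ising form of [P, Lemma 2.1].

**Lemma 3.** Let $s\subset E$ satisfy $\sum_{f\in s}K_f\le\kappa'$. Obtain $K'$ by multiplying the couplings in $s$ by some $t\in[0,1]$. Then
$$\langle\sigma_A\rangle_K-\langle\sigma_A\rangle_{K'}\le e^{2\kappa'}\sum_{f\in s}K_f\,\partial_f\langle\sigma_A\rangle_K .$$

*Proof.* Let $u(t)=\langle\sigma_A\rangle_{K'}$ and $Q=\sum_{f\in s}K_f\sigma_f$. Then $u'=\langle\sigma_A;Q\rangle\ge0$, and
$$u''=\langle\sigma_A;Q^2\rangle-2\langle Q\rangle u'\ge-2\kappa'u'.$$
Hence $u'(t)\le e^{2\kappa'}u'(1)$ on $[0,1]$. Integrate. ∎

### Random currents

A current $n\in\mathbb N^E$ has weight $\prod_fK_f^{n_f}/n_f!$. Its source set $\partial n$ consists of the vertices of odd degree. As a source set, $xz$ means $\{x\}\triangle\{z\}$. For a pair $(n_1,n_2)$, weights multiply, and connections use the edges where $n_1+n_2>0$.

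The switching lemma [A] gives two standard identities. First, for independent sourceless currents, $\mathbf P(x\leftrightarrow z)=\langle\sigma_x\sigma_z\rangle^2$. Second, for $f=uv$,
$$\partial_f\langle\sigma_x\sigma_z\rangle=Z^{-2}\,\mathrm{weight}\{\partial n_1=xz\triangle uv,\ \partial n_2=\emptyset,\ x\nleftrightarrow z\}.\tag{2}$$

For $A\subset S\subset V$, let $c_S(A)$ be the weight of the pairs of currents on $S$ that have $\partial n_1=A$, have $\partial n_2=\emptyset$, and connect all of $S$. Set
$$W_A(S)=c_S(A)\,Z_{V\setminus S}^2/Z^2 .$$
Decomposing according to the cluster of $x$ gives
$$\sum_{S\ni x,u}W_{xu}(S)=\langle\sigma_x\sigma_u\rangle,\qquad \sum_{S\ni x,u}W_\emptyset(S)=\langle\sigma_x\sigma_u\rangle^2.\tag{3}$$
In (2), parity forces the cluster of $x$ to contain exactly one of $u,v$. Therefore
$$\partial_f\langle\sigma_x\sigma_z\rangle=\sum_{S\ni x,u;\ S\not\ni v,z}W_{xu}(S)\,\langle\sigma_v\sigma_z\rangle_{V\setminus S}\ +\ (\text{the same with }u,v\text{ exchanged}).\tag{4}$$

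We also record that for every $U\subset V$ and every edge $f$,
$$\partial_f\log(Z_U/Z)=1_{f\subset U}\langle\sigma_f\rangle_U-\langle\sigma_f\rangle\le0.\tag{5}$$

Now fix distinct vertices $o,y,g$, and let $H^*$ be $H$ with $o$ and $g$ identified. Define
$$m=\langle\sigma_o\sigma_g\rangle,\qquad I=\langle\sigma_o\sigma_g;\sigma_o\sigma_y\rangle,\qquad a=\langle\sigma_o\sigma_y\rangle_{H^*},\qquad d=\frac I{1+m}.\tag{6}$$
Let $\mathcal S$ be the family of sets $S\subset V$ with $o\in S$ and $y,g\notin S$. For $S\in\mathcal S$, write $r_S=\langle\sigma_y\sigma_g\rangle_{V\setminus S}$.

**Lemma 4.** We have $d=a-\langle\sigma_o\sigma_y\rangle$. Moreover, for every edge $f$,
$$\sum_{S\in\mathcal S}W_\emptyset(S)\le1,\qquad \sum_{S\in\mathcal S}W_\emptyset(S)\,r_S=I,\qquad \sum_{S\in\mathcal S}W_\emptyset(S)\,\partial_fr_S\le4\,\partial_fa .$$

*Proof.* Identifying $o$ and $g$ multiplies the spin weight by $1+\sigma_o\sigma_g$. So $Z_{H^*}=(1+m)Z$ and
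$$a=\frac{\langle\sigma_o\sigma_y\rangle+\langle\sigma_g\sigma_y\rangle}{1+m}.$$
This gives the formula for $d$. The bound on the first sum follows from (3) with $x=u=o$. The second sum is (4) with $x=u=o$, $v=y$, $z=g$, after adding an edge $oy$ of coupling zero if necessary.

For the third sum, let $f=uv$. Only sets $S$ avoiding $u$ and $v$ contribute. By (2) on $V\setminus S$, the quantity $Z^2W_\emptyset(S)\partial_fr_S$ is the weight of the pairs on $H$ such that $\partial n_1=yg\triangle uv$, $\partial n_2=\emptyset$, $y\nleftrightarrow g$, and the cluster of $o$ is $S$.

These sets of pairs are disjoint for different $S$. In each such pair the cluster of $y$ contains neither $o$ nor $g$. So each pair is counted in formula (2) for $\partial_fa$ on $H^*$. The sum is thus at most $(Z_{H^*}/Z)^2\partial_fa\le4\partial_fa$. ∎

## 3. A one-sided logarithmic Sobolev inequality

For a continuous $F:[0,1]^N\to[0,\infty)$, define
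$$F_k^-(x)=\min_{0\le t\le x_k}F(x_1,\dots,x_{k-1},t,x_{k+1},\dots,x_N),\qquad b_k(F)=1-F_k^-/F,$$
with $b_k(F)=0$ where $F=0$. Thus $b_k(F)\in[0,1]$ is the largest relative loss caused by lowering coordinate $k$. Clearly
$$b_k(F_1F_2)\le b_k(F_1)+b_k(F_2),\qquad b_k(F)=0\ \text{ if $F$ is nonincreasing in }x_k.\tag{7}$$

**Lemma 5.** Let $\mathbb E$ be a product probability measure on $[0,1]^N$, and let $\mathbb E_k$ average coordinate $k$ only. Let $r>0$ be continuous and nondecreasing in each coordinate, with $r\le R\,\mathbb E_kr$ for all $k$, where $R\ge1$. Then for every continuous $F\ge0$,
$$\mathbb E\Big[F\log\frac r{\mathbb Er}\Big]\le\frac{R^2}2\sum_k\mathbb E\big[F\,b_k(F)^2\big].$$

*Proof.* Let $r_k=\mathbb E[r\mid x_1,\dots,x_k]$ and $\gamma_k=r_k/r_{k-1}-1$. Then
$$\log(r/\mathbb Er)=\sum_k\log(1+\gamma_k).$$
Each $\gamma_k$ is nondecreasing in $x_k$ and satisfies $\mathbb E_k\gamma_k=0$ and $0<1+\gamma_k\le R$. By Taylor's formula, $\log(1+\gamma_k)\le\gamma_k-\gamma_k^2/(2R^2)$.

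The function $F_k^-$ is nonincreasing in $x_k$. Chebyshev's association inequality in that coordinate gives $\mathbb E[F_k^-\gamma_k]\le0$. Since $F-F_k^-=Fb_k(F)$,
$$\mathbb E[F\log(1+\gamma_k)]\le\mathbb E\Big[F\Big(b_k(F)\gamma_k-\frac{\gamma_k^2}{2R^2}\Big)\Big]\le\frac{R^2}2\,\mathbb E[F\,b_k(F)^2].$$
Sum over $k$. ∎

## 4. Few couplings can have a large effect

This section is deterministic. Write $t_f=\tanh K_f$ and $\ell(s)=1+\log(1/s)$.

**Lemma 6.** For all vertices $x,z$ and all $E'\subset E$,
$$\sum_{f\in E'}t_f\,\partial_f\langle\sigma_x\sigma_z\rangle\le2|E'|^{7/8}.$$

*Proof.* We may assume $x\ne z$ and ignore loops. For $f=uv$, let
$$X(A,B)=Z^{-2}\sum_{S,T}c_S(A)\,c_T(B)\,Z^2_{V\setminus(S\cup T)},$$
where the sum is over disjoint sets $S\ni x,u$ and $T\ni v,z$. The first term of (4) equals $X(xu,vz)$.

Sum over $S$ first, using (3) on $V\setminus T$. With $T$ ranging over the sets that contain $v,z$ and avoid $x,u$, we get
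$$X(xu,vz)=\sum_TW_{vz}(T)\langle\sigma_x\sigma_u\rangle_{V\setminus T},\qquad X(\emptyset,vz)=\sum_TW_{vz}(T)\langle\sigma_x\sigma_u\rangle^2_{V\setminus T}.$$
Since $\sum_TW_{vz}(T)\le1$, Cauchy–Schwarz gives $X(xu,vz)^2\le X(\emptyset,vz)$. Summing over $T$ first gives in the same way $X(\emptyset,vz)^2\le X(\emptyset,\emptyset)$. Also
$$X(\emptyset,\emptyset)=\mathbf P(x\leftrightarrow u,\ v\leftrightarrow z,\ x\nleftrightarrow z).$$
Let $\pi_f$ be the $\mathbf P$-probability that $f$ carries no current and is pivotal for $x\leftrightarrow z$. Adding the two terms of (4), we obtain
$$(\partial_f\langle\sigma_x\sigma_z\rangle)^4\le8\pi_f .$$

Condition on the parities of both sourceless currents on all edges. The edges where both currents are even then carry nonzero total current independently, with probabilities $1-\cosh^{-2}K_f=t_f^2$. Hence the variables
$$\zeta_f=1\{n_{1,f},n_{2,f}\text{ even}\}\,\big(1\{n_{1,f}+n_{2,f}>0\}-t_f^2\big)$$
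are orthogonal in $L^2(\mathbf P)$ and have norm at most one. Moreover $\mathbf E[1_{x\leftrightarrow z}\zeta_f]=t_f^2\pi_f$.

Bessel's inequality gives $\sum_ft_f^4\pi_f^2\le1$. Therefore $\sum_f(t_f\partial_f\langle\sigma_x\sigma_z\rangle)^8\le64$, and Hölder's inequality finishes the proof. ∎

**Lemma 7.** Suppose all $K_f\le\kappa$. Let $\Phi$ be either a two-point function or the quantity $I$ of (6), and assume $\Phi(K)>0$. Let $0\le K^{(1)},\dots,K^{(n)}\le K$ be coupling vectors. Suppose each differs from $K$ on at most $\Delta$ edges, and each edge is changed in at most three of them. If $\eta>0$ and $\Phi(K^{(i)})\le(1-\eta)\Phi(K)$ for all $i$, then
$$n\le C\,\big(\ell(\Phi(K))/\eta\big)^{16},\qquad C=C(\kappa,\Delta).$$

*Proof.* **Step 1: write $\Phi$ as a probability.** Split each edge into at most four parallel edges, so that $K^{(i)}$ is obtained by deleting at most $3\Delta$ edges of total coupling at most $\kappa\Delta$. Discard edges of coupling zero. Let $P$ be the law of two independent Edwards–Sokal samples $(\sigma,\omega)$ and $(\sigma',\omega')$.

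If $\Phi=\langle\sigma_x\sigma_z\rangle$, let $\mathcal E=\{x\leftrightarrow z\text{ in }\omega\}$. Then $\Phi=P(\mathcal E)$.

If $\Phi=I$, fix $\sigma_o=\sigma_o'=1$. This does not change the law of $(\omega,\omega')$. With $N=\{x:\sigma_x\ne\sigma'_x\}$,
$$I=\tfrac12E[(\sigma_y-\sigma_y')(\sigma_g-\sigma_g')]=2E[\sigma_y\sigma_g\,1_{y,g\in N}].$$
Given $N$, the spins $\sigma|_N$ form a zero-field Ising model on $N$ with couplings $2K$. The edges of $\omega\cup\omega'$ inside $N$ form its FK configuration. So $I=2P(\mathcal E)$, where $\mathcal E$ is the event that $\omega\cup\omega'$ connects $y$ to $g$ inside $N$.

Let $s_i$ be the set of edges deleted in $K^{(i)}$, taken in both copies, so that $|s_i|\le6\Delta$. Let $Y_i$ indicate that some edge of $s_i$ is open, and put $Y=\frac1n\sum_iY_i$. Conditioning on $Y_i=0$ deletes $s_i$. Therefore
$$1-\eta\ge\frac{\Phi(K^{(i)})}{\Phi(K)}=\frac{P(\mathcal E\mid Y_i=0)}{P(\mathcal E)}=\frac{P(Y_i=0\mid\mathcal E)}{P(Y_i=0)}.$$
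Since $P(Y_i=0)\ge e^{-4\kappa\Delta}$, it follows that
$$E[Y\mid\mathcal E]-EY\ge e^{-4\kappa\Delta}\eta.\tag{8}$$

**Step 2: one edge has little effect on $Y$.** Take any FK measure $\phi$ with couplings in $(0,\kappa]$, and put $p_f=1-e^{-2K_f}\le2t_f$. For $e\ne f$, the Edwards–Sokal coupling gives
$$\operatorname{Cov}(\omega_e,\omega_f)=\tfrac14p_ep_f\,\partial_f\langle\sigma_e\rangle,\qquad \operatorname{Var}(\omega_e)\ge\tfrac12p_ee^{-2\kappa}.$$
By Lemma 6, for any edge set $E'$,
$$\sum_{f\in E'}\big[\phi(\omega_f\mid\omega_e=1)-\phi(\omega_f\mid\omega_e=0)\big]\le1+2e^{2\kappa}|E'|^{7/8}.$$

The pair $(\omega,\omega')$ is an FK configuration on two disjoint copies of the graph. After conditioning on some edges, it is an FK configuration on a minor. Take $E'=\bigcup_is_i$. Both $Y$ and $\frac3n\sum_{f\in E'}\omega_f-Y$ are increasing. By positive association, revealing one more edge therefore changes the conditional mean of $Y$ by at most $Cn^{-1/8}$.

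**Step 3: moments.** By Step 2, conditioning on the states of at most $j$ of the sets $s_i$ changes the mean of $Y$ by at most $Cjn^{-1/8}$. Expanding $Y^j$ one factor at a time gives
$$E[Y^j]\le(EY+Cjn^{-1/8})^j.$$
By Jensen's inequality, $E[Y^j]\ge P(\mathcal E)\,E[Y\mid\mathcal E]^j$. Take $j$th roots, and use $Y\le1$ and $e^{-s}\ge1-s$:
$$E[Y\mid\mathcal E]-EY\le\frac{\log(1/P(\mathcal E))}j+Cjn^{-1/8}.$$
Choose $j=\lceil n^{1/16}\rceil$ and compare with (8). ∎

## 5. A decorrelation estimate

Until Section 7.4, assume $J_e\in[0,1]$ and $\mathbb EJ_e>0$. Fix $\kappa\ge1$ and let $\beta,h\in(0,\kappa]$. Constants $c,C,L_*$ depend only on $\Delta,\kappa,\rho$ and $\mathbb EJ_e$.

Let $H_\Lambda$ be the graph on $\Lambda\cup\{g\}$ with two kinds of edges:

- *lattice edges* $xy$, with $K_{xy}=\beta J_{xy}\xi_x\xi_y$;
- *ghost edges* $xg$, with $K_{xg}=h$.

Then $\langle\sigma_x\rangle_{\Lambda,\beta,h}=\langle\sigma_x\sigma_g\rangle_{H_\Lambda}$. We regard all $J_e$ and $\xi_x$ as variables in $[0,1]$, and write
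$$\mathcal D=\beta\partial_\beta=\sum_{f\text{ lattice}}K_f\partial_f .$$

Freeze some of the disorder variables. Call the others *free*, and let $\mathbb E'$ average over the free ones.

**Proposition 8.** Let $L\ge L_*$, and assume the following.

1. $w\ge0$ is continuous and nonincreasing in the free variables.
2. $r=\langle\sigma_y\sigma_g\rangle_U$ for some vertex set $U\ni y,g$ of $H_\Lambda$, and $\mathbb E'r\le e^{-L}$.
3. Either $d=a=r$, or $d>0$ and $a$ are given by (6) on a fixed graph obtained from $H_\Lambda$ by deleting and contracting edges.

Then
$$\mathbb E'[wrd]\le CL^{-18/17}\,\mathbb E'\big[w(d\,\mathcal Dr+r\,\mathcal Da)\big]+CL^{-3}\,\mathbb E'[w(r+d)].$$

*Proof.* We first check the hypothesis of Lemma 5. The function $r$ is positive because $h>0$, and it is nondecreasing. Since $\partial_f^2r=-2\langle\sigma_f\rangle_U\,\partial_fr\le0$ for $f\subset U$, we have $r\ge J_f\cdot r|_{J_f=1}$. Hence averaging over $J_f$ gives at least $(\mathbb EJ_f)\,r$. Averaging over a site variable gives at least $\rho r$.

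So Lemma 5 applies with $R=1/\min(\rho,\mathbb EJ_e)$. Taking $F=wrd$ and using (7),
$$\mathbb E'\big[wrd\,(L-\log(1/r))\big]\le R^2\,\mathbb E'\Big[wrd\sum_k\big(b_k(r)^2+b_k(d)^2\big)\Big].\tag{9}$$

Lowering one variable multiplies at most $\Delta$ couplings by a common factor, and each coupling involves at most three variables. By Lemma 4, $a-d$ is nondecreasing, so a loss in $d$ is at most the corresponding loss in $a$. Lemma 3, applied to $r$ and to $a$, gives
$$\sum_kb_k(r)\le C\,\frac{\mathcal Dr}r,\qquad \sum_kb_k(d)\le C\,\frac{\mathcal Da}d.\tag{10}$$

When $d=I/(1+m)$, (7) gives $b_k(d)\le b_k(I)$, and also $\ell(I)\le\ell(d)$. So in both cases Lemma 7 gives
$$\#\{k:b_k(r)\ge\eta\}\le C\eta^{-16}\ell(r)^{16},\qquad \#\{k:b_k(d)\ge\eta\}\le C\eta^{-16}\ell(d)^{16}.\tag{11}$$

Now use $\sum_kb_k^2\le\eta\sum_kb_k+\#\{k:b_k\ge\eta\}$ with $\eta=L^{-1/17}$. From (9)–(11),
$$L\,\mathbb E'[wrd]\le CL^{-1/17}\,\mathbb E'[w(d\,\mathcal Dr+r\,\mathcal Da)]+CL^{16/17}\,\mathbb E'\big[wrd\,(\ell(r)^{16}+\ell(d)^{16})\big].$$
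For $s\in(0,1]$, separating the cases $s\ge L^{-4}$ and $s<L^{-4}$ shows that
$$s\,\ell(s)^{16}\le C(\log L)^{16}s+CL^{-3}.$$
So the last term is at most
$$CL^{16/17}(\log L)^{16}\,\mathbb E'[wrd]+CL^{-2}\,\mathbb E'[w(r+d)].$$
For $L\ge L_*$, the first coefficient is at most $L/2$. Absorb that term on the left and divide by $L/2$. ∎

## 6. The differential inequality

Let $o\in\Lambda$ and $m=\langle\sigma_o\rangle_{\Lambda,\beta,h}$. Define
$$q=\frac{2m}{1+m},\qquad \Psi_\Lambda(\beta,h)=\mathbb Eq,\qquad M(\beta,h)=\sup_\Lambda\mathbb Em .$$
Note that $m\le q\le2m$ and $\mathcal Dm\le2\mathcal Dq$. By transitivity, $\mathbb E\langle\sigma_y\rangle_{\Lambda,\beta,h}\le M(\beta,h)$ for every $y\in\Lambda$.

**Proposition 9.** There are constants $C_0,L_*$ with the following property. If $L\ge L_*$ and $M(\beta,h)\le\rho e^{-L}$, then for every finite $\Lambda\ni o$,
$$\Psi_\Lambda\le(1+C_0L^{-3})\,h\,\partial_h\Psi_\Lambda+C_0L^{-18/17}\,\beta\,\partial_\beta\Psi_\Lambda .$$

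*Proof.* Steps 1 and 2 hold for fixed disorder. We derive them for positive couplings, and they extend to nonnegative couplings by continuity.

**Step 1: an exploration.** Let $\phi$ and $\psi$ be the FK measures of $H_\Lambda$ and $H_\Lambda^*$, viewed on the same edge set. Let $A$ be the event that $o\leftrightarrow g$ in $H_\Lambda$. Then $\psi=(1+1_A)\phi/(1+m)$. In particular $\psi(A)=q$ and $\phi/2\le\psi\le2\phi$.

Fix an order of the edges and start with $T=\{o\}$. At each step, examine the first unexamined edge of $H_\Lambda$ with exactly one endpoint in $T$. If it is open, add its other endpoint to $T$. Stop when $g\in T$ or when no such edge remains. At that point $1_A$ is determined.

A *history* $\tau$ records the sets $E_1$ and $E_0$ of open and closed edges examined so far. The set of possible histories does not depend on the disorder. Let $H_\tau$ be obtained by deleting $E_0$ and contracting the tree $E_1$ to one vertex, again called $o$. Loops are kept. The identity $e^{K\sigma_f}=e^{-K}+2\sinh K\cdot1_{\sigma_f=1}$ gives
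$$\phi(\tau)=\prod_{f\in E_1}\sinh K_f\prod_{f\in E_0}e^{-K_f}\cdot\frac{Z_{H_\tau}}{Z_{H_\Lambda}}.\tag{12}$$
With $m_\tau=\langle\sigma_o\sigma_g\rangle_{H_\tau}$, we have $q_\tau:=\psi(A\mid\tau)=2m_\tau/(1+m_\tau)$.

For a nonterminal $\tau$, let $e$ be the next edge and $y$ its endpoint outside $T$. Let $\tau1$ and $\tau0$ be the extensions in which $e$ is open and closed. Put
$$p_\tau=\psi(\omega_e=1\mid\tau),\qquad \delta_\tau=q_{\tau1}-q_{\tau0}\in[0,1].$$
Then $q_\tau=p_\tau q_{\tau1}+(1-p_\tau)q_{\tau0}$, and terminal values are $0$ or $1$. Orthogonality of martingale increments, and differentiation of this recursion, give
$$q(1-q)=\sum_\tau\psi(\tau)\,p_\tau(1-p_\tau)\,\delta_\tau^2,\qquad \partial q=\sum_\tau\psi(\tau)\,\delta_\tau\,\partial p_\tau .\tag{13}$$
Here $\partial$ is $\partial_\beta$ or $\partial_h$, and the sums run over nonterminal histories. Moreover
$$p_\tau=\tfrac12(1-e^{-2K_e})(1+a_\tau),\qquad a_\tau=\langle\sigma_o\sigma_y\rangle_{H_\tau^*}.\tag{14}$$
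In particular $\partial p_\tau\ge0$.

**Step 2: ghost steps and lattice steps.** If $y=g$, then $p_\tau=1-e^{-2h}$, so
$$p_\tau(1-p_\tau)\le2he^{-2h}=h\,\partial_hp_\tau.$$
By (13), these histories contribute at most $h\,\partial_hq$ to $q(1-q)$.

If $y\ne g$, let $I_\tau$ and $d_\tau$ be the quantities (6) on $H_\tau$. They are positive by Lemma 4 (take $S=\{o\}$), because the edge $yg$ is still present. We compute $\partial_eq_\tau$ in two ways, from (1) and from $\partial_em_\tau=I_\tau$:
$$(1+a_\tau)(1-p_\tau)\,\delta_\tau=\frac{2I_\tau}{(1+m_\tau)^2}.$$
Hence $I_\tau/4\le\delta_\tau\le2e^{2\kappa}I_\tau$. By (14),
$$p_\tau\le2K_e,\qquad \mathcal Dp_\tau\ge e^{-2\kappa}K_e(1+\mathcal Da_\tau).$$
Write $\sum'$ for the sum over nonterminal histories with $y\ne g$. Then (13) yields
$$q-q^2\le h\,\partial_hq+C\sum\nolimits'K_e\,\phi(\tau)\,I_\tau^2,\tag{15}$$
$$\mathcal Dq\ge c\sum\nolimits'K_e\,\phi(\tau)\,I_\tau\,(1+\mathcal Da_\tau).\tag{16}$$

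**Step 3: averaging one history.** Fix a history $\tau$ with $y\ne g$, and a set $S\in\mathcal S$ of the graph $H_\tau$. Let $U$ be the complement of $S$ in $H_\tau$. It induces the same subgraph in $H_\tau$ as in $H_\Lambda$.

Declare free the variables $J_f$ for lattice edges $f\subset U$, and the variables $\xi_z$ for $z\in U\setminus\{y,g\}$. Freeze all others. Let $r=r_S$, and let
$$w=K_e\,\phi(\tau)\,W_\emptyset(S)=K_e\,c_S(\emptyset)\prod_{f\in E_1}\sinh K_f\prod_{f\in E_0}e^{-K_f}\cdot\frac{Z_U}{Z_{H_\Lambda}}\cdot\frac{Z_U}{Z_{H_\tau}} .$$
Here $W_\emptyset$ and $c_S$ refer to $H_\tau$, and we used (12).

The factors $K_e$, $c_S(\emptyset)$ and $\prod_{E_1}\sinh K_f$ do not involve the free variables. The remaining factors are nonincreasing, by (5). So $w$ is nonincreasing in the free variables.

If $\xi_y=0$, then $w=0$. If $\xi_y=1$, then $r$ depends only on the free variables, and
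$$\mathbb E'r=\mathbb E[r\mid\xi_y=1]\le M(\beta,h)/\rho\le e^{-L}.$$
So Proposition 8 applies with $d=d_\tau$ and $a=a_\tau$.

Average its conclusion over the frozen variables and sum over $S$. Lemma 4 gives
$$\mathbb E[K_e\phi(\tau)I_\tau d_\tau]\le CL^{-18/17}\,\mathbb E[K_e\phi(\tau)(4d_\tau+I_\tau)\,\mathcal Da_\tau]+CL^{-3}\,\mathbb E[K_e\phi(\tau)(I_\tau+d_\tau)].$$
Since $I_\tau/2\le d_\tau\le I_\tau$,
$$\mathbb E[K_e\phi(\tau)I_\tau^2]\le CL^{-18/17}\,\mathbb E[K_e\phi(\tau)I_\tau(1+\mathcal Da_\tau)].$$

**Step 4: summation.** Sum over $\tau$ and use (15) and (16):
$$\Psi_\Lambda-\mathbb Eq^2\le h\,\partial_h\Psi_\Lambda+CL^{-18/17}\,\mathcal D\Psi_\Lambda .$$
Finally, apply Proposition 8 with all variables free, $w=1$, and $d=a=r=m$. This gives
$$\mathbb Eq^2\le4\,\mathbb Em^2\le CL^{-18/17}\,\mathcal D\Psi_\Lambda+CL^{-3}\,\Psi_\Lambda .$$
Add the last two inequalities and rearrange, increasing $L_*$ if necessary. ∎

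## 7. Proof of Theorem 1

### 7.1 Small magnetization implies finite susceptibility

**Proposition 10.** There is a constant $C_1$ with the following property. If $0<\beta\le\kappa$, $L\ge L_*$ and $m^*(\beta)<\frac\rho2e^{-L}$, then
$$\chi\big(\beta\exp(-C_1L^{-1/17})\big)<\infty .$$

*Proof.* Let $\Psi=\sup_\Lambda\Psi_\Lambda$, so that $M\le\Psi\le2M$. For every $n$ we have $M(\beta,h)\le\mathbb E\langle\sigma_o\rangle^+_{B_n,\beta,h}$. Hence $\lim_{h\downarrow0}M(\beta,h)\le m^*(\beta)$. We can therefore choose $h_0\in(0,\kappa]$ with $\Psi(\beta,h_0)\le\rho e^{-L}$.

Put $L_k=2^kL$ and $\beta_0=\beta$, and define
$$\beta_{k+1}=\beta_k\exp(-C_0L_k^{-1/17}),\qquad h_{k+1}=h_k\exp(-L_k-C_0L_k^{-2}).$$
We show by induction that $\Psi(\beta_k,h_k)\le\rho e^{-L_k}$.

Assume this for $k$, and consider the path
$$\beta(s)=\beta_k\exp(-C_0L_k^{-18/17}s),\qquad h(s)=h_k\exp(-(1+C_0L_k^{-3})s),\qquad 0\le s\le L_k .$$
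It ends at $(\beta_{k+1},h_{k+1})$. By monotonicity, $M\le\rho e^{-L_k}$ along the path. Proposition 9 then gives
$$\frac{d}{ds}\Psi_\Lambda(\beta(s),h(s))\le-\Psi_\Lambda(\beta(s),h(s)).$$
So $\Psi_\Lambda(\beta_{k+1},h_{k+1})\le\rho e^{-2L_k}$ for every $\Lambda$, which completes the induction.

The sequence $\beta_k$ decreases to $\beta_\infty=\beta\exp(-C_1L^{-1/17})$, where $C_1=C_0/(1-2^{-1/17})$. Also $h_k\to0$, and
$$h_k\ge h_0\exp(-L_k-2C_0L^{-2}).$$
Thus $M(\beta_\infty,h_k)/h_k$ is bounded in $k$. For every finite $\Lambda\ni o$,
$$\sum_{y\in\Lambda}\mathbb E\langle\sigma_o\sigma_y\rangle_{\Lambda,\beta_\infty,0}=\lim_k\frac{\mathbb E\langle\sigma_o\rangle_{\Lambda,\beta_\infty,h_k}}{h_k}\le\sup_k\frac{M(\beta_\infty,h_k)}{h_k}.$$
Let $\Lambda$ increase to $\mathbb G$. ∎

Given $\beta<\beta_c$, pick $\beta'\in(\beta,\beta_c)$ and $\kappa\ge\beta'$. Since $m^*(\beta')=0$, Proposition 10 applies at $\beta'$ with arbitrarily large $L$. Hence $\chi(\beta)<\infty$.

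### 7.2 Finite susceptibility implies exponential decay

Take a finite subgraph of $\mathbb G$ with a marked vertex $z$, which may be formed by identifying several vertices. The random couplings may be multiplied by deterministic factors in $[0,1]$. We claim that for $x\ne z$ and $f=uv$,
$$\mathbb E\,\partial_f\langle\sigma_x\sigma_z\rangle\le\mathbb E\langle\sigma_x\sigma_u\rangle_{V\setminus\{z\}}\,\mathbb E\langle\sigma_v\sigma_z\rangle+\mathbb E\langle\sigma_x\sigma_v\rangle_{V\setminus\{z\}}\,\mathbb E\langle\sigma_u\sigma_z\rangle.\tag{17}$$
A correlation on $V\setminus\{z\}$ that involves $z$ is read as zero.

To prove this, fix a term of (4) and freeze the variables of the edges and vertices inside $S$. By (5), $W_{xu}(S)$ is nonincreasing in the remaining variables. The factor $\langle\sigma_v\sigma_z\rangle_{V\setminus S}$ depends only on those variables, and is nondecreasing in them. The Harris inequality gives
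$$\mathbb E\big[W_{xu}(S)\langle\sigma_v\sigma_z\rangle_{V\setminus S}\big]\le\mathbb E[W_{xu}(S)]\;\mathbb E\langle\sigma_v\sigma_z\rangle .$$
Decomposing according to the cluster of $z$ instead of that of $x$ gives
$$\sum_{S\ni x,u;\ S\not\ni z}W_{xu}(S)=\sum_{T\ni z;\ T\not\ni x,u}W_\emptyset(T)\langle\sigma_x\sigma_u\rangle_{V\setminus T}\le\langle\sigma_x\sigma_u\rangle_{V\setminus\{z\}} .$$
This proves (17).

Now let $n>k$. Take the ball $B_n$ with all exterior vertices identified to $z$, so that $\theta_n=\mathbb E\langle\sigma_o\sigma_z\rangle$. Multiply the couplings of the edges leaving $B_k$ by $\lambda\in[0,1]$. At $\lambda=0$ the correlation vanishes. Integrating (17) in $\lambda$ gives
$$\theta_n\le\alpha_k\,\theta_{n-k-1},\qquad \alpha_k=\beta\Delta\sum_{y\in B_{k+1}\setminus B_{k-1}}G_\beta(o,y).$$
If $\chi(\beta)<\infty$, then $\alpha_k<1$ for some $k$, and $\theta_n$ decays exponentially. In particular $m^*(\beta)=0$.

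Together with Section 7.1, this proves (a) and (b) for $J_e\le1$. Rescaling $\beta$ gives them for all bounded laws.

### 7.3 The quantitative bounds

Let $\chi_\Lambda=\max_{x\in\Lambda}\sum_{z\in\Lambda}\mathbb E\langle\sigma_x\sigma_z\rangle_{\Lambda,\beta,0}$. Summing (17) over $f$ and $z$ gives $\chi_\Lambda'\le\Delta\chi_\Lambda^2$ for almost every $\beta$. As in the classical argument for the pure model, $1/\chi_\Lambda$ is then $\Delta$-Lipschitz, and so is its limit $1/\chi$. By (b), $1/\chi$ vanishes above $\beta_c$. This gives the first bound in (c).

Comparison with the pure model shows that $\beta_c>0$. For $\beta\in(\beta_c,\beta_c+1]$, take $\kappa=\beta_c+1$ and
$$L=\max\big\{L_*,\ (2C_1/\log(\beta/\beta_c))^{17}\big\}.$$
Then $\beta\exp(-C_1L^{-1/17})>\beta_c$, so the susceptibility there is infinite. Proposition 10 forces $m^*(\beta)\ge\frac\rho2e^{-L}$. This is the second bound in (c).

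### 7.4 Unbounded couplings

The case $J\equiv0$ is trivial, so assume $\mathbb P(J_e>0)>0$. We claim that for every $\beta<\beta'$ there is $D<\infty$ such that, on every finite graph and for every vertex set $A$,
$$\mathbb E\langle\sigma_A\rangle_{\beta J}\le\mathbb E\langle\sigma_A\rangle_{\beta'(J\wedge D)}.\tag{18}$$

As in [P], we replace the couplings one at a time. Edges with a vacant endpoint need no change. With $t=\tanh K_f$, and with a subscript $0$ meaning $K_f=0$,
$$\langle\sigma_A\rangle=\langle\sigma_A\rangle_0+\langle\sigma_A;\sigma_f\rangle_0\,\frac t{1+\langle\sigma_f\rangle_0\,t}.$$
The last fraction lies in $[0,1]$, and its derivative in $t$ is at least $1/4$. So the replacement increases its mean by at least
$$\tfrac14\,\mathbb E\big[(\tanh\beta'J_f-\tanh\beta J_f)\,1_{J_f\le D}\big]-\mathbb P(J_f>D).$$
This is positive for large $D$, which proves (18).

For (a), choose $\beta<\beta'<\beta_c$. Truncation cannot decrease the critical point, so the bounded case applies to $J\wedge D$ at $\beta'$. Inequality (18) transfers both conclusions to $J$ at $\beta$.

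For (b), suppose $\chi(\beta')<\infty$. By Section 7.2, every truncated model has zero magnetization at $\beta'$. By (18), $m^*(\beta)=0$ for all $\beta<\beta'$. Hence $\beta'\le\beta_c$. This completes the proof of Theorem 1. ∎

## 8. Proof of Corollary 2

Let $\beta_{sd}$ solve the stated equation. Let $\bar\phi^0_\beta\le\bar\phi^1_\beta$ be the averaged free and wired FK measures on $\mathbb Z^2$.

Planar duality replaces $K$ by $K^*$, where $\sinh2K\,\sinh2K^*=1$. At $\beta_{sd}$ it exchanges the two coupling values, so it preserves the disorder law. Hence, under $\bar\phi^0_{\beta_{sd}}$, the dual configuration has law $\bar\phi^1_{\beta_{sd}}$, up to a shift.

Suppose $\beta_{sd}<\beta_c$. By Theorem 1, under $\bar\phi^0_{\beta_{sd}}$ both primal and dual connections to distance $n$ have exponentially small probability. But an $(n+1)\times n$ rectangle always has a primal horizontal crossing or a dual vertical crossing. A union bound gives a contradiction for large $n$. So $\beta_c\le\beta_{sd}$.

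The reverse inequality is due to Chayes and Shtengel; here is a short derivation. The measure $\bar\phi^0_{\beta_{sd}}$ is invariant under the lattice symmetries, ergodic under translations, and positively associated [CS, Proposition 6 and Theorem 10]. For such a measure, infinite primal and dual clusters cannot coexist [GKR]. If it percolated, so would the larger measure $\bar\phi^1_{\beta_{sd}}$, which is the law of its dual. Therefore $\bar\phi^0_\beta$ does not percolate for $\beta\le\beta_{sd}$.

Finally, $\bar\phi^0_\beta=\bar\phi^1_\beta$ for all but countably many $\beta$ [W, Theorem 2.3]. Thus $m^*(\beta)=0$ for all $\beta<\beta_{sd}$, and $\beta_c\ge\beta_{sd}$. ∎
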